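\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorema}{Theorem}
\newtheorem{corollarya}[theorema]{Corollary}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmrk}[thrm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\LL}{\mathscr L}
\newcommand{\J}{\mathscr J}
\newcommand{\BB}{\mathscr B}
\newcommand{\F}{\mathfrak F}
\newcommand{\vf}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The obstacle problem for master equations]{The regular free boundary in the obstacle problem for master equations without symmetry or scaling}
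\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the optimal regularity of solutions, and the regularity of the free boundary near regular points, in the obstacle problem for \emph{master equations}, the space-time nonlocal equations whose model is the fractional heat equation. The jump measure may couple space and time, it may be non-symmetric and singular, and its order may change from one scale to another. In this generality there is no extension problem, no Harnack inequality and no distinguished H\"older exponent. We prove that the regularity is dictated by one-dimensional Wiener--Hopf profiles, one for each direction, and that near regular points the free boundary is a $H^{1+\beta,\frac{1+\beta}2}$ graph. As an application we obtain the sharp theory for the parabolic thin obstacle problem with an arbitrary Muckenhoupt $A_2$ weight in the extension variable.
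\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of the problem}
The subject of this paper is the obstacle problem
\begin{equation}\label{pb}
\min\{\LL u+qu,\ u-\psi\}=0\quad\text{in }\Rn\times\R,
\end{equation}
where $q\in[0,1]$ and $\LL$ is a \emph{master operator}
\begin{equation}\label{op}
\LL u(x,t)=\int\big(u(x,t)-u(x+z,t-\tau)+1_{\{|z|<r\}}\,z\cdot\nabla u(x,t)\big)\,\J(dz,d\tau)+d_r\cdot\nabla u(x,t).
\end{equation}
Here $\nabla$ is the gradient in $x$, and $\J$ is a nonnegative measure on the set of nonzero jumps $Y=(z,\tau)\in\Rn\times[0,\infty)$. The radius $r>0$ is arbitrary, since a change of $r$ is compensated by a change of the vector $d_r$. Such operators govern continuous time random walks, see \cite{CS}, and \eqref{pb} is the corresponding optimal stopping problem.

Put $\|Y\|=\max\{|z|,\sqrt\tau\}$. We assume that there are $\la\in(0,1/2)$ and a positive function $T$, with $T(1)=1$, such that for all $0<r<R$ and all unit vectors $e\in\Rn$
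\begin{gather}
(R/r)^{\la}\le T(R)/T(r)\le (R/r)^{2-\la},\tag{H1}\label{H1}\\
\J(\{\|Y\|\ge r\})+\frac{|d_r|}{r}\le \frac1{\la T(r)},\tag{H2}\label{H2}\\
\J(\{z\cdot e\ge r,\ |z|\le r/\la\})\ge \frac{\la}{T(r)}.\tag{H3}\label{H3}
\end{gather}
One should think of $T(r)$ as the time that the underlying process needs to travel a distance $r$. Condition \eqref{H3} says that at each scale a definite fraction of the jumps points into any given half-space. Nothing else is required. The measure $\J$ may be purely atomic, the jumps $z$ and $-z$ may have unrelated intensities, and $T$ need not be comparable to a power. No lower bound is imposed on the jumps in time, so that stationary problems are included.

The model is the fractional heat operator $(\p_t-\Delta)^s$, for which $T(r)=r^{2s}$. Its obstacle problem is equivalent to a thin obstacle problem for the equation
\begin{equation}\label{ext}
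\omega(y)\p_tU-\operatorname{div}_{x,y}(\omega(y)\nabla_{x,y}U)=0,\qquad y>0,
\end{equation}
with $\omega(y)=y^{1-2s}$. The optimal regularity of solutions and the regularity of the free boundary near regular points were proved by Athanasopoulos, Caffarelli and Milakis \cite{ACM} and, in a purely local form, by Banerjee, Danielli, Garofalo and Petrosyan \cite{BDGP}; see \cite{DGPT,PZ} for $s=1/2$. These proofs rest on monotonicity formulas which use the exact homogeneity of $\omega$. They do not reach the other weights in the class of Chiarenza and Serapioni \cite{CSe}, nor operators which have no extension.

More is known for stationary problems. After the work \cite{CSS} on the fractional Laplacian, Caffarelli, Ros-Oton and Serra \cite{CRS} and Figalli, Ros-Oton and Serra \cite{FRS} treated homogeneous kernels comparable to $|z|^{-n-2s}$. The paper \cite{FRS} also covers operators $\p_t+L$ and some non-symmetric ones, such as the critical drift of \cite{FR}. For symmetric kernels, Ros-Oton and Weidner removed either the homogeneity \cite{RW2} or the pointwise bounds \cite{RW1}. In the latter case they need an $L^p$ density on the sphere with $p>\frac n{2s}$, and they leave open the classification of blow-ups without it. Linear boundary estimates are available for non-symmetric stable operators \cite{DRSV} and for all symmetric operators of order $2s$ \cite{GR}. Obstacle problems with a Caputo derivative are considered in \cite{TQR}. To our knowledge, the optimal regularity has not been determined for any of the following: general kernels coupling space and time, kernels which are neither symmetric nor homogeneous, and kernels of no fixed order. We treat the three situations together.

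\subsection{Notations}
We write $Z=(x,t)$ and $Q_r(Z_0)=B_r(x_0)\times[t_0-r^2,t_0+r^2]$. The parabolic H\"older classes $H^{\ell,\ell/2}$ are those of \cite{DGPT}. In particular, $\|\psi\|_{H^{2,1}}$ is the largest of the $L^\infty$ norms of $\psi$, $\nabla\psi$, $D^2_x\psi$ and $\p_t\psi$. A constant is \emph{universal} if it depends only on $n$ and $\la$, and $f\asymp g$ means that $f/g$ lies between two positive constants. The \emph{free boundary} $\Gamma(u)$ is the boundary of $\{u>\psi\}$ in $\R^{n+1}$.

Let $\mu$ be the image of $\J$ under $(z,\tau)\mapsto z$. On functions of $x$ alone, $\LL$ acts as a stationary operator $L$ with jump measure $\mu$. We denote by $\F$ the class of stationary operators satisfying \eqref{H1}--\eqref{H3}. It is invariant under the rescalings
\[
L_r[v(r\,\cdot)]=T(r)\,(Lv)(r\,\cdot),\qquad T_r(R)=T(rR)/T(r).
\]

For each unit vector $e$ there is a unique continuous nondecreasing function $b_e$ on $\R$ such that
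\[
L[b_e(x\cdot e)]=0\ \text{ in }\{x\cdot e>0\},\qquad b_e=0\ \text{ on }(-\infty,0],\qquad b_e(1)=1,
\]
see Lemmas~\ref{L:profile} and \ref{L:liou}. We call it the \emph{profile} of $L$ in the direction $e$. It is the renewal function of a Wiener--Hopf factor of the one-dimensional projection of $L$. It is subadditive, so its primitive $\BB_e(r)=\int_0^rb_e$ satisfies $\frac12rb_e(r)\le\BB_e(r)\le rb_e(r)$.

Lemma~\ref{L:profile} also provides a universal $\delta\in(0,\la/2)$ and a continuous increasing function $\vf$, with $\vf(1)=1$, such that for all $e$ and all $0<r<R$
\begin{gather}
c\Big(\frac Rr\Big)^{\delta}\le\frac{b_e(R)}{b_e(r)}\le C\Big(\frac rR\Big)^{\delta}\frac{\vf(R)}{\vf(r)},\label{bphi}\\
\frac{\vf(R)}{\vf(r)}\le C\Big(\frac rR\Big)^{\delta}\min\Big\{\frac Rr,\frac{T(R)}{T(r)}\Big\}.\label{gauge}
\end{gather}
We put $\vf_r(R)=\vf(rR)/\vf(r)$. Thus $\vf$ separates all the profiles from the errors produced by the obstacle and by the time variable:
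\begin{equation}\label{sep}
r^{1-\delta}+T(r)\le C\vf(r),\qquad \vf(r)\le Cr^\delta b_e(r)\qquad(0<r\le1).
\end{equation}
Summing \eqref{H2} over dyadic shells we also obtain, for all $r>0$,
\begin{equation}\label{tails}
\int_{\|Y\|<r}\|Y\|^2\,d\J\le \frac{Cr^2}{T(r)},\qquad \int_{\|Y\|\ge r}\vf(\|Y\|)\,d\J\le \frac{C\vf(r)}{T(r)}.
\end{equation}

\subsection{Main results}
Throughout, $\LL$ satisfies \eqref{H1}--\eqref{H3}, the obstacle is normalized by $\|\psi\|_{H^{2,1}}\le1$, and $u$ is the solution of \eqref{pb} constructed in Section~\ref{S:exist}.

\begin{theorema}[Optimal regularity]\label{T:1}
The solution $u$ is Lipschitz in $t$ and $C^1$ in $x$. For every $Z\in\R^{n+1}$ and $0<r\le1$,
\[
\osc_{Q_r(Z)}\nabla u\le C\max_{|e|=1}b_e(r),
\]
where $C$ is universal.
\end{theorema}

In other words, the solution is as regular as the worst half-space permits. Each of the profiles $b_e$ does occur for some smooth obstacle, see Remark~\ref{R:sharp}.

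\begin{theorema}[Smoothness of the regular set]\label{T:2}
There are universal constants $C,\beta>0$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item For every $Z_0\in\Gamma(u)$ there exist $a\in[0,C]$ and a unit vector $\nu$ such that
\begin{equation}\label{expansion}
\sup_{Q_r(Z_0)}\big|u-\psi-a\,\BB_\nu((x-x_0)\cdot\nu)\big|\le Cr^{1+\beta}b_\nu(r),\qquad 0<r\le1.
\end{equation}
If $a=0$, this holds for every $\nu$.
\item The points at which $a>0$ form a relatively open subset of $\Gamma(u)$. Near each of them, after a rotation of $\Rn$,
\[
\{u>\psi\}=\{x_n>g(x_1,\dots,x_{n-1},t)\}\quad\text{with}\quad g\in H^{1+\beta,\frac{1+\beta}2},
\]
and $\nu$ is the spatial normal to the graph.
\end{enumerate}
\end{theorema}

The profiles can be computed in many cases.

\begin{corollarya}\label{C:3}
\begin{enumerate}[\upshape(i)]
\item If $L$ is symmetric, then $b_e\asymp\sqrt T$ for all $e$.
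\item If $-L$ generates a strictly $\alpha$-stable process $X$, then $b_e(r)=r^{\gamma(e)}$ with $\gamma(e)=\alpha\,\Pp(X_1\cdot e<0)$. Hence $u\in H^{1+\gamma,(1+\gamma)/2}$ with $\gamma=\min_e\gamma(e)$.
\item Let $\omega$ be an even $A_2$ weight on $\R$, and let $\LL u=-\lim_{y\to0^+}\omega\,\p_yU$ be the Dirichlet-to-Neumann operator of \eqref{ext}. Then Theorems~\ref{T:1} and \ref{T:2} apply, with constants depending on $n$ and $\omega$, and
\[
b_e(r)\asymp\Big(\int_0^r\frac{dy}{\omega(y)}\Big)^{1/2}.
\]
\end{enumerate}
\end{corollarya}

In (iii), \eqref{pb} with $q=0$ is the thin obstacle problem for \eqref{ext}. The choice $\omega=|y|^{1-2s}$ gives back the exponent $1+s$ and the regularity of the free boundary obtained in \cite{BDGP}, with obstacles in $H^{2,1}$ in place of $H^{4,2}$. We stress that, unlike \cite{BDGP}, we work in the whole space, and that we make no claim on the structure of the set where $a=0$.

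A word about the proofs is in order. From \cite{PZ,BDGP} we take the idea of using the boundedness of $\p_tu$ to freeze time, and from \cite{CRS,FRS} that of blowing up to convex solutions. Both steps meet an obstruction. First, the right-hand side of the frozen equation inherits the regularity of the worst direction, which may be too low for the direction at hand. We therefore use only its oscillation, measured against the size of the solution at the same scale. Second, the boundary Harnack principle, on which the known classifications of blow-ups rely, fails under \eqref{H1}--\eqref{H3}. We replace it by the observation that a Lipschitz function cannot satisfy the Hopf lemma along a boundary ray of a convex contact set, because $b_e(r)\gg r$. Finally, since $b_e(r)/b_{e'}(r)$ can be unbounded for $e'$ arbitrarily close to $e$, the normal has to be found before the profile. Both come from one lemma, which says that the values of certain vector fields approach a line at a power rate. Its proof is a blow-up argument in the manner of \cite{RS,RW2}.

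The paper is organized as follows. Section~\ref{S:exist} recalls the construction of the solution. Section~\ref{S:red} contains the reduction to a stationary problem and the classification of convex solutions. Theorem~\ref{T:2} is proved in Section~\ref{S:reg}, and Theorem~\ref{T:1} and Corollary~\ref{C:3} in Section~\ref{S:opt}. The linear theory is developed in the Appendix, which is independent of the other sections.

\section{Existence of solutions and first estimates}\label{S:exist}

Let $\mathcal X$ be the L\'evy process in $\R^{n+1}$ with generator $-\LL$. For $q>0$ we set
\begin{equation}\label{value}
u(Z)=\sup_\theta\E\big[e^{-q\theta}\psi(Z+\mathcal X_\theta)\big],
\end{equation}
where $\theta$ ranges over all stopping times, and the payoff is $0$ on $\{\theta=\infty\}$. Every function in the supremum has $H^{2,1}$ norm at most $1$. Therefore
\begin{equation}\label{basic}
|u|\le1,\qquad|\nabla u|\le1,\qquad|\p_tu|\le1,\qquad D_x^2u\ge-I.
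\end{equation}
By the general theory of optimal stopping \cite[Chapter~I]{PS}, $u\ge\psi$, and $e^{-q\sigma}u(Z+\mathcal X_\sigma)$ is a supermartingale in $\sigma$. It is a martingale until $Z+\mathcal X$ enters $\{u=\psi\}$. Consequently, in the sense of distributions,
\begin{equation}\label{weak}
(\LL+q)u\ge0\ \text{ in }\R^{n+1},\qquad(\LL+q)u=0\ \text{ in }\{u>\psi\}.
\end{equation}
As $q\downarrow0$ the functions \eqref{value} increase, and by \eqref{basic} they converge locally uniformly. We take the limit as the solution for $q=0$. It satisfies \eqref{basic} and \eqref{weak}, and these are the only properties of $u$ used in Sections~\ref{S:red} and \ref{S:reg}.

\section{Reduction to a stationary problem and convex solutions}\label{S:red}

\subsection{The equation at a fixed time}
Let $w=u-\psi\ge0$. Since $w$ is bounded and Lipschitz, the function
\[
G(x,t)=\int\big(w(x+z,t-\tau)-w(x+z,t)\big)\,\J(dz,d\tau)
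\]
is bounded and continuous, and $\LL w=Lw-G$. Put $F=G-\LL\psi-qu$, which is continuous as well. From \eqref{weak} we obtain, for every $t$,
\begin{equation}\label{slice}
Lw(\cdot,t)\ge F(\cdot,t)\ \text{ in }\Rn,\qquad\text{with equality in }\{w(\cdot,t)>0\}.
\end{equation}

Fix $Z_0\in\Gamma(u)$ and translate it to the origin. We define $W=w(\cdot,0)$ and
\[
M(r)=\frac1r\sup_{B_r}W,\qquad N(r)=\frac{M(r)}{\vf(r)},\qquad N^*(r)=\sup_{R\ge r}N(R).
\]
Note that $N$ is continuous, and that $N\le2$ on $[1,\infty)$. When $M(r)>0$ we consider the rescalings
\[
w_r(x,t)=\frac{w(rx,r^2t)}{rM(r)},\qquad W_r=w_r(\cdot,0),\qquad F_r(x,t)=\frac{T(r)F(rx,r^2t)}{rM(r)}.
\]
They satisfy \eqref{slice} with $L_r$ and $F_r$ in place of $L$ and $F$.

\begin{lemma}\label{L:red}
Let $r\le1$, $N(r)\ge1$ and $N^*(r)\le\Lambda N(r)$. Put $\ve=1/N(r)$. Then, for $|t|\le1$ and $R\ge1$,
\begin{gather}
D_x^2w_r\ge-C\ve I,\qquad|\p_tw_r|\le C\ve,\qquad|\nabla w_r(x,t)|\le C\Lambda\,\vf_r(1+|x|),\label{red1}\\
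\osc_{B_R}F_r(\cdot,t)\le C\Lambda R^2\ve^{\delta/3}.\label{red2}
\end{gather}
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{basic}, since $r/M(r)\le C\ve$ by \eqref{sep}. If $\rho\le1$, then $0\le w\le2\rho M(2\rho)+2\rho^2$ in $B_{2\rho}\times[-\rho^2,\rho^2]$. By semiconvexity, $|\nabla w|\le C(M(2\rho)+\rho)$ in $Q_\rho$. As $|\nabla w|\le2$ everywhere, we conclude that
\begin{equation}\label{gradcyl}
\sup_{Q_\rho}|\nabla w|\le C\Lambda N(r)\vf(\rho)\qquad\text{for all }\rho\ge r.
\end{equation}
This completes the proof of \eqref{red1}.

We now estimate the oscillation of $F(\cdot,t)$ in $B_{Rr}$ for $|t|\le r^2$. Write $\LL\psi$ as in \eqref{op} with radius $r$. By \eqref{H2} and \eqref{tails}, the jumps with $\|Y\|<r$ and the gradient terms contribute at most $CRr^2/T(r)$. For the other jumps, the $x$-gradient of $\psi(x,t)-\psi(x+z,t-\tau)$ is bounded by $C\min\{\|Y\|,1\}\le C\vf(\|Y\|)$. Hence, using \eqref{sep} and \eqref{tails},
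\[
\osc_{B_{Rr}}\,(\LL\psi+qu)\le CR\,\frac{r\vf(r)}{T(r)}.
\]
We split the integral defining $G$ at $\|Y\|=Sr$, where $S\ge R$. For the short jumps we use $|\p_tw|\le2$, and for the long ones \eqref{gradcyl} with $\rho=2\|Y\|$. This gives
\[
\osc_{B_{Rr}}G\le\frac{C(Sr)^2}{T(Sr)}+CRr\Lambda N(r)\frac{\vf(Sr)}{T(Sr)}\le C\big(S^2+R\Lambda N(r)S^{-\delta}\big)\frac{r\vf(r)}{T(r)}.
\]
Dividing by $rN(r)\vf(r)/T(r)$ and choosing $S=R\ve^{-1/3}$ we obtain \eqref{red2}.
\end{proof}

\subsection{Classification of convex solutions}
Limits of the $W_r$ grow too fast for $L$ to be applied to them. If $|\nabla W|\le C\vf(1+|x|)$, we use instead
\[
\widetilde LW(x)=LW(x)+\int\min\{1,|z|^2\}\,W(z)\,\mu(dz),
\]
where the two integrals are to be merged into one. The long jumps then involve only $W(x+z)-W(z)$, so the integral converges by \eqref{tails}. For bounded $W$, the functions $\widetilde LW$ and $LW$ differ by a constant. In general
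\[
L[W(\cdot+y)-W]=(\widetilde LW)(\cdot+y)-\widetilde LW.
\]

\begin{thrm}\label{T:class}
Let $L\in\F$ and let $\vf$ be any increasing function satisfying \eqref{gauge}. Let $W\ge0$ be convex and not identically zero, with $|\nabla W|\le C\vf(1+|x|)$. Suppose that $K$ is a closed convex set with $0\in K\subset\{W=0\}$, and that, for some constant $c_0$, the distribution $\widetilde LW-c_0$ is a nonnegative measure supported in $K$. Then
\[
K=\{x\cdot e\le h\},\qquad W(x)=a\,\BB_e(x\cdot e-h)
\]
for some $a>0$, $h\ge0$ and some unit vector $e$.
\end{thrm}

\begin{proof}
\emph{Step 1: $K$ has interior points.} By convexity, the jumps with $|z|<1$ give a nonpositive contribution to $\widetilde LW$. The remaining terms are locally bounded. Thus the measure $\widetilde LW-c_0$ has a locally bounded density. If $K$ had empty interior it would be a null set, and we would have $\widetilde LW=c_0$ in $\Rn$. By Lemma~\ref{L:liou}(i) each increment $W(\cdot+y)-W$ would be constant. Then $W$ would be affine, hence zero.

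\emph{Step 2: if $K$ is a cone, it is a half-space.} Let $p\in\p K$, $p\ne0$. There is a unit vector $e\perp p$ such that $\Pi=\{x\cdot e>0\}$ does not meet $K$. As $W$ is convex and vanishes on the ray through $p$, it is nonincreasing in the direction $p$. Hence
\[
v(x)=W(x-p)-W(x)
\]
is nonnegative in $\Rn$. Moreover $Lv=0$ in $\Pi$, and $v(p)=0$.

Suppose that $v\not\equiv0$ in $\Pi$. Then $v>0$ in $\Pi$ by Lemma~\ref{L:jump}(ii). Lemma~\ref{L:bar}(ii) and \eqref{sep} give
\[
v(p+re)\ge c\,b_e(r)\ge c\,r^{1-\delta}\qquad\text{for small }r>0.
\]
This is impossible, since $v$ is locally Lipschitz. Therefore $v=0$ in $\Pi$. The convex function $W$ is then bounded on a line parallel to $p$, and so it is invariant in the direction $p$.

Since $W$ is not constant, $\p K$ cannot span $\Rn$. A proper closed convex cone with interior points whose boundary lies in a hyperplane is a half-space.

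\emph{Step 3: $K$ is always a half-space.} Define $M$ and $N$ for this $W$ as before. The function $N$ is bounded on $[1,\infty)$, so there are $R_k\uparrow\infty$ with $N^*(R_k)\le2N(R_k)$. The convex functions $W(R_k\cdot)/(R_kM(R_k))$ have supremum $1$ in $B_1$, and their gradients are bounded by $C\vf_{R_k}(1+|x|)$. The sets $K/R_k$ decrease to the recession cone $K_\infty$ of $K$. The rescaled constants $c_0$ stay bounded, as one sees by testing the equation outside $K/R_1$. By the compactness of $\F$ (see the Appendix), a subsequence converges to a function which satisfies the hypotheses of the theorem for a limit operator and for the set $K_\infty$. By Step~2, $K_\infty$ is a half-space. Since $K_\infty\subset K\ne\Rn$ and $K$ is convex, $K=\{x\cdot e\le h\}$.

\emph{Step 4: the profile.} By convexity, $W$ depends only on $x\cdot e$. Write $W=\int_0^{x\cdot e-h}v$. Then $v$ is nondecreasing, vanishes on $(-\infty,0)$, and $L[v(x\cdot e)]=0$ in $\{x\cdot e>0\}$. Lemma~\ref{L:int}, applied to its mollifications, shows that $v$ is continuous on $(0,\infty)$.

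If $v(0^+)>0$, the functions $v(r\,\cdot)$ converge as $r\to0$ to a positive multiple of $1_{(0,\infty)}$. The latter would then be a solution in $\{x\cdot e>0\}$ for some $L'\in\F$. But
\[
L'1_{\{x\cdot e>0\}}=\mu'(\{z\cdot e\le-x\cdot e\})>0\quad\text{in }\{x\cdot e>0\}
\]
by \eqref{H3}. Thus $v$ is continuous on $\R$, and $v=ab_e$ by Lemma~\ref{L:liou}(ii).
\end{proof}

\section{Regular free boundary points}\label{S:reg}

\subsection{Blow-ups and the definition of regular points}
In the next lemma the operator, the solution and the free boundary point may all depend on $k$.

\begin{lemma}\label{L:blow}
Suppose that $r_k\le1$, $N(r_k)\to\infty$ and $N^*(r_k)\le\Lambda N(r_k)$. Write $w_k=w_{r_k}$ and $L_k=L_{r_k}$. Along a subsequence, $L_k$ converges to some $L_\infty\in\F$, and for some unit vector $e$
\[
w_k\to\frac{\BB_e(x\cdot e)}{\BB_e(1)},\qquad\nabla w_k\to\frac{b_e(x\cdot e)}{\BB_e(1)}\,e
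\]
uniformly on $B_R\times[-1,1]$ for every $R$. Here $b_e$ is the profile of $L_\infty$. Moreover, for every $R,\sigma>0$ and all large $k$,
\begin{equation}\label{sets}
w_k=0\ \text{ where }x\cdot e\le-\sigma,\qquad w_k>0\ \text{ where }x\cdot e\ge\sigma,\qquad\text{in }B_R\times[-1,1].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{red1} a subsequence converges to a convex function $W_\infty(x)\ge0$, with $W_\infty(0)=0$ and $\sup_{B_1}W_\infty=1$. Let $t_k\in[-1,1]$ be arbitrary and put $v_k=w_k(\cdot,t_k)$. Then $\widetilde L_kv_k\ge f_k$, with equality in $\{v_k>0\}$, where $f_k$ differs from $F_{r_k}(\cdot,t_k)$ by a constant. We test this equation in a ball where $W_\infty>0$ and use \eqref{red2}. It follows that $f_k$ converges locally uniformly to a constant $c_0$, and that $\widetilde L_\infty W_\infty-c_0$ is a nonnegative measure supported in $\{W_\infty=0\}$. Theorem~\ref{T:class} gives $W_\infty=a\BB_e(x\cdot e-h)$. This function is $C^1$, so the convergence of the gradients follows from semiconvexity.

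In $\{x\cdot e<h\}$ the function $\widetilde L_\infty W_\infty$ is continuous and depends only on $x\cdot e$. It is strictly decreasing in this variable, by \eqref{H3}. Being at least $c_0$, it is strictly larger than $c_0$.

Suppose that $v_k(x_k)>0$ and $x_k\to\bar x$, with $\bar x\cdot e<h$. Let $\chi$ be a cut-off function supported in $\{x\cdot e<h\}$ and equal to $1$ near $\bar x$. Let $\zeta$ be smooth, positive except for $\zeta(0)=0$, and equal to $1$ outside $B_1$. For $\kappa>0$ consider
\[
g_k=\chi v_k-\kappa\zeta(\cdot-x_k).
\]
Since $\chi v_k\to0$ uniformly, $g_k$ has a positive global maximum at a point $y_k\to\bar x$, and $v_k(y_k)>0$. Since $(1-\chi)v_k\to W_\infty$, in a neighborhood of $y_k$ we have
\[
L_kg_k\le f_k-\widetilde L_k[(1-\chi)v_k]+C\kappa+o(1)\le c_0-\widetilde L_\infty W_\infty(\bar x)+C\kappa+o(1).
\]
For small $\kappa$ the right-hand side is negative, against the maximum principle \eqref{MP}.

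Thus, for large $k$, $w_k$ vanishes on any given compact subset of $\{x\cdot e<h\}\times[-1,1]$. As the origin is a free boundary point of $w_k$, we must have $h=0$. The lemma follows.
\end{proof}

\begin{lemma}\label{L:prop}
There are universal constants $A>2$ and $\beta_0\in(0,\delta]$ such that, if $N(r_0)=N^*(r_0)\ge A$, then
\begin{equation}\label{prop}
N(r)\ge c\,(R/r)^{\beta_0}N(R)\qquad\text{for }0<r\le R\le r_0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sep} there is a universal $\rho\in(0,1)$ such that, for every rescaling of $L$ and every $e$, we have $\BB_e(\rho)/\BB_e(1)\ge\rho b_e(\rho)/2\ge3\rho\vf(\rho)$. Lemma~\ref{L:blow} with $\Lambda=1$, together with the continuity of the profiles (Lemma~\ref{L:liou}), gives a universal $A>2$ such that
\[
N(r)=N^*(r)\ge A\quad\Longrightarrow\quad N(\rho r)\ge2N(r).
\]
Starting from $r_0$, let $r_{j+1}$ be a maximum point of $N$ on $[\rho r_j,r_j]$. By induction, $N^*(r_{j+1})=N(r_{j+1})\ge2N(r_j)$, and so $r_j\to0$. Since $rM(r)$ is nondecreasing, $cN(r_{j+1})\le N\le N(r_{j+1})$ on $[r_{j+1},r_j]$. This yields \eqref{prop} for any $\beta_0\le\log2/\log(1/\rho)$.
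\end{proof}

\begin{dfn}
A point $Z_0\in\Gamma(u)$ is \emph{regular} if $N(r)\ge A$ for some $r$. The largest such $r$ is its \emph{critical radius} $r_0$.
\end{dfn}

At a point which is not regular we have $M\le A\vf$. By \eqref{basic} and \eqref{sep}, the estimate \eqref{expansion} then holds with $a=0$, for every $\nu$ and every $\beta\le\delta$.

At a regular point, $r_0<1$ and $N(r_0)=N^*(r_0)=A$. By \eqref{prop}, Lemma~\ref{L:red} applies at all scales $r\le r_0$, with $\Lambda$ universal and $\ve\le C(r/r_0)^{\beta_0}$. Likewise, Lemma~\ref{L:blow} applies whenever $r_k/r_0\to0$.

\subsection{Convergence to a line}
Let the origin be a regular point. In this subsection we replace $W$, $L$, $\vf$ and the profiles by their rescalings at the radius $r_0$. We refer to this as working in \emph{normalized variables}. Then $M(1)=1$, $M\le\vf$ on $[1,\infty)$, and \eqref{prop} reads
\begin{equation}\label{Mgrowth}
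\frac{M(R)}{M(r)}\le C\Big(\frac rR\Big)^{\beta_0}\frac{\vf(R)}{\vf(r)},\qquad0<r\le R\le1.
\end{equation}
Suprema involving $\nabla W$ are taken over points of differentiability.

\begin{lemma}\label{L:line}
Let $\bv$ be one of the following vector fields:
\begin{enumerate}[\upshape(a)]
\item $\bv=\nabla W$;
\item $\bv=(\nabla W,\,b_\nu(x\cdot\nu))$, where $\nu$ is a unit vector such that, for some universal $C_1,\beta_1>0$,
\[
W>0\ \text{ in }\{x\cdot\nu>C_1|x|^{1+\beta_1}\},\qquad W=0\ \text{ in }\{x\cdot\nu<-C_1|x|^{1+\beta_1}\}.
\]
\end{enumerate}
Put $m(r)=\sup_{B_r}|\bv|$. There are a universal $\beta\in(0,\beta_0]$ and a line $\ell$ through the origin such that
\[
\sup_{B_r}\dist(\bv,\ell)\le Cr^\beta m(r),\qquad0<r\le1.
\]
\end{lemma}

\begin{proof}
By \eqref{red1}, $m\asymp M$ on $(0,1]$ in case (a), and $m\asymp M+b_\nu$ in case (b). In both cases $m$ satisfies \eqref{Mgrowth}, and $m\le C\vf$ on $[1,\infty)$. Set $\kappa=\beta_0\delta/6$ and fix
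\[
0<\beta<\tfrac{\delta}{4}\min\{\kappa,\beta_1\},
\]
where $\beta_1=1$ in case (a).

Let $E(r)$ be the minimum of $\sup_{B_r}\dist(\bv,\ell)$ over all lines $\ell$ through the origin, and let $\ell_r$ attain it. Evaluating at a point of $B_r$ where $|\bv|\ge m(r)/2$, we see that
\begin{equation}\label{angle}
\angle(\ell_r,\ell_{r'})\le C\,\frac{E(r)+E(r')}{m(r)}\qquad\text{for }r\le r'\le\min\{2r,1\}.
\end{equation}
It is therefore enough to prove that $\Theta(r)=E(r)/(r^\beta m(r))$ is universally bounded. Indeed, the lines $\ell_r$ then converge at the rate $r^\beta$.

\emph{Step 1: the blow-up sequence.} Suppose the contrary. Then there are operators, solutions, regular points and radii $r_k$ such that
\[
\Theta_k=\Theta(r_k)\ge\tfrac12\sup_{[r_k,1]}\Theta,\qquad\Theta_k\to\infty.
\]
Since $E\le m$, we have $r_k\to0$. Write $W_k$, $L_k$, $\vf_k$ for the rescalings at the radius $r_k$, and $m_k=m(r_k)$, $E_k=E(r_k)$. By Lemma~\ref{L:blow} and the continuity of the profiles, we may assume that
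\begin{equation}\label{first}
\bv(r_kx)/m_k\to\mathbf a\,b(x\cdot e)\quad\text{locally uniformly},\qquad|\mathbf a|=1,
\end{equation}
where $b$ is the profile of $L_\infty$ in the direction $e$. In case (b), $e$ is the limit of the vectors $\nu$, by \eqref{sets}. In particular $E_k/m_k\to0$, and $\ell_{r_k}$ is spanned by a unit vector $\mathbf a_k\to\mathbf a$.

Let $V_k$ be a component of $\bv(r_k\cdot)/E_k$ along a unit vector orthogonal to $\mathbf a_k$. Summing \eqref{angle} we get
\begin{equation}\label{Vgrowth}
\sup_{B_R}|V_k|\le CR^\beta\,\frac{m(Rr_k)}{m_k}\le C\vf_k(R),\qquad1\le R\le1/r_k.
\end{equation}
The bound by $C\vf_k(R)$ persists for $R\ge1/r_k$, because $E_k\ge r_k^\beta m_k\ge c\vf(r_k)$. Furthermore,
\[
V_k=p_k\cdot\nabla W_k+p_k'\,b^k(x\cdot\nu),\qquad|p_k|+|p_k'|\le Cr_k^{-\beta},
\]
where $b^k$ is the profile of $L_k$ in the direction $\nu$. In case (a), $p_k'=0$.

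\emph{Step 2: $V_k$ converges to a multiple of $b(x\cdot e)$.} Let $\eta=r_k^\kappa$, let $\xi$ be a unit vector with $p_k=|p_k|\xi$, and define
\[
V_k^\pm(x)=\int_0^1V_k(x\pm\theta\eta\xi)\,d\theta,\qquad D_k^\pm(x)=\pm\frac{W_k(x\pm\eta\xi)-W_k(x)}{\eta}.
\]
Thus $V_k^\pm$ is the sum of $|p_k|D_k^\pm$ and of an average of translates of $p'_kb^k$. By semiconvexity, and since the modulus of continuity of $b^k$ is $C\eta^\delta$ at the scale $\eta$,
\begin{equation}\label{sandwich}
V_k^--o(1)\le V_k\le V_k^++o(1).
\end{equation}
The functions $V_k^+$ and $V_k^-$ are continuous and bounded by $C\vf_k(1+|x|)$, and $V_k^+-V_k^-\to0$ weakly.

Fix $R\ge1$. By \eqref{slice} and \eqref{red2}, in $B_{4R}$ we have
\begin{equation}\label{kato}
L_kD_k^\pm\le C_Rr_k^{\kappa}\ \text{ in }\{D_k^\pm>0\},\qquad L_kD_k^\pm\ge-C_Rr_k^{\kappa}\ \text{ in }\{D_k^\pm<0\}.
\end{equation}
For example, $D_k^+(x)>0$ implies $W_k(x+\eta\xi)>0$, so the equation holds near $x+\eta\xi$ and the inequality holds near $x$. Both bounds in \eqref{kato} are valid wherever $W_k$ is positive at the two points involved. Since $\beta<\kappa$, it follows from \eqref{sets} that $L_kV_k^\pm\to0$ locally uniformly in $\{x\cdot e>0\}$.

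We claim that for every $\sigma>0$ and all large $k$
\begin{equation}\label{bdry}
|V_k^\pm|\le C_R(x\cdot e+\sigma)_+^\delta+o(1)\qquad\text{in }B_R.
\end{equation}
In case (a), $V_k^\pm=|p_k|D_k^\pm$ vanishes in $B_{4R}\cap\{x\cdot e\le-\sigma\}$. So \eqref{bdry} follows from \eqref{kato} and Lemma~\ref{L:bar}(i). In case (b), put $\sigma_k=C_R\,r_k^{\beta_1}+2\eta$. Then $D_k^\pm=0$ in $B_{4R}\cap\{x\cdot\nu\le-\sigma_k\}$, and Lemma~\ref{L:bar}(i) applied to $D_k^\pm$ and $-D_k^\pm$ gives
\[
|V_k^\pm|\le C_R\,r_k^{-\beta}\sigma_k^\delta=o(1)\qquad\text{in }B_{2R}\cap\{x\cdot\nu\le\sigma_k\}.
\]
In the rest of $B_{2R}$ we have $|L_kV_k^\pm|=o(1)$. A second application of Lemma~\ref{L:bar}(i) gives \eqref{bdry}.

By \eqref{bdry} and Lemma~\ref{L:int}, along a subsequence $V_k^+$ and $V_k^-$ converge locally uniformly to one continuous function $V$. By \eqref{sandwich}, so does $V_k$. The limit satisfies $L_\infty V=0$ in $\{x\cdot e>0\}$ and vanishes elsewhere. By \eqref{first} and \eqref{Vgrowth}, $\sup_{B_R}|V|\le CR^\beta b(R)$ for $R\ge1$. Lemma~\ref{L:liou}(ii) now shows that $V$ is a multiple of $b(x\cdot e)$.

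\emph{Step 3: conclusion.} We apply Step~2 to an orthonormal basis of $\mathbf a_k^\perp$. We obtain bounded vectors $\mathbf c_k\perp\mathbf a_k$ such that, uniformly in $B_1$,
\[
\bv(r_kx)=m_k\big(b(x\cdot e)+o(1)\big)\mathbf a_k+E_k\big(b(x\cdot e)\,\mathbf c_k+o(1)\big),
\]
the last term being orthogonal to $\mathbf a_k$. Hence in $B_{r_k}$ the distance of $\bv$ from the line spanned by $m_k\mathbf a_k+E_k\mathbf c_k$ is $o(E_k)$. This contradicts the definition of $E_k$.
\end{proof}

\subsection{Regularity of the free boundary near regular points}
We return to the original variables. Let $Z_0=0$ be regular, with critical radius $r_0$. By Lemma~\ref{L:blow}, when $r/r_0$ is universally small, $w_r$ is close to a half-space solution with some direction $e_r$. The directions at comparable scales are close to each other. By Lemma~\ref{L:line}(a) they are also close to the line $\ell$. We can thus orient $\ell=\R\nu$ so that $e_r$ may be replaced by $\nu$.

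In other words, for every $\sigma>0$ there is $c(\sigma)>0$, otherwise universal, such that for $r\le c(\sigma)r_0$
\begin{gather}
w=0\ \text{ in }Q_r\cap\{x\cdot\nu\le-\sigma r\},\qquad w>0\ \text{ in }Q_r\cap\{x\cdot\nu\ge\sigma r\},\label{flat}\\
\Big|\nabla W-\frac{rM(r)}{\BB_\nu(r)}\,b_\nu(x\cdot\nu)\,\nu\Big|\le\sigma M(r)\quad\text{in }B_r,\label{close}\\
|\nabla W-(\nabla W\cdot\nu)\nu|\le C(r/r_0)^\beta M(r)\quad\text{in }B_r.\label{trans}
\end{gather}

\emph{Step 1: openness.} Let $Z_1\in\Gamma(u)\cap Q_\rho$. We use the subscript $1$ for quantities centered at $Z_1$. For $r\ge\rho$, the bound on $\p_tw$ gives
\[
\tfrac12M(r)-r\le M_1(2r)\le\tfrac32M(3r)+r.
\]
We also have $r\le CM(r)/N(r)\le C(r/r_0)^{\beta_0}M(r)$. Hence there is a universal $c_1>0$ such that $M_1(2r)\asymp M(r)$ for $\rho\le r\le c_1r_0$, and, by \eqref{prop}, $N_1(2c_1r_0)\ge A$. Thus every point of $\Gamma(u)\cap Q_{c_1r_0}$ is regular, with critical radius at least $c_1r_0$. In particular \eqref{flat}--\eqref{trans} hold at all these points, with new universal constants.

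\emph{Step 2: the normal is H\"older continuous.} Let $\sigma$ and $\rho/r_0$ be universally small. Let $\mathbf g$ and $\mathbf g_1$ be the averages over $B_\rho$ of $\nabla w(\cdot,0)$ and $\nabla w(\cdot,t_1)$. The divergence theorem gives
\[
|\mathbf g-\mathbf g_1|\le C\rho\le C(\rho/r_0)^{\beta_0}M(\rho).
\]
By \eqref{trans}, $\mathbf g$ and $\mathbf g_1$ lie within $C(\rho/r_0)^\beta M(\rho)$ of the lines $\R\nu$ and $\R\nu_1$ respectively. By \eqref{close}, $\mathbf g\cdot\nu\ge cM(\rho)$ and $\mathbf g_1\cdot\nu_1\ge-C\sigma M(\rho)$. It follows that
\begin{equation}\label{normal}
|\nu-\nu_1|\le C(\rho/r_0)^\beta.
\end{equation}
The same estimate holds for any two free boundary points near $Z_0$.

\emph{Step 3: the graph.} Rotate so that $\nu=e_n$, and let $\rho/r_0$ be universally small. By \eqref{flat}, for $|x'|\le\rho/2$ and $|t|\le\rho^2$ the segment $\{x'\}\times[-\rho/2,\rho/2]\times\{t\}$ contains a point of $\Gamma(u)$. We apply \eqref{flat} at that point, at all small scales, and recall \eqref{normal}. We find that $w>0$ above it and $w=0$ below it, and that it is the only point of $\Gamma(u)$ on the segment. Call its height $g(x',t)$.

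By \eqref{flat} again, $g$ is Lipschitz with respect to the parabolic distance. It is also differentiable in $x'$, and the spatial normal at $Z_1$ is $\nu_1$. Thus \eqref{normal} gives $\nabla_{x'}g\in H^{\beta,\beta/2}$.

To improve the regularity in time we argue as in \cite{BDGP}. At a point $Z_1$ of the graph, \eqref{close}, \eqref{prop} and \eqref{sep} give, for small $r$,
\[
w(x_1+re_n,t_1)\ge c\,rM_1(r)\ge c\,r\vf(r)\ge c\,r^{2-\delta}.
\]
So $w(x_1+re_n,t)>0$ as soon as $2|t-t_1|<cr^{2-\delta}$. Interchanging $t$ and $t_1$ we conclude that
\[
|g(x',t)-g(x',t_1)|\le C|t-t_1|^{\frac1{2-\delta}}.
\]
Since $\frac1{2-\delta}\ge\frac{1+\beta}2$, we have proved that $g\in H^{1+\beta,\frac{1+\beta}2}$.

\subsection{The expansion at regular points}
By \eqref{normal} and Step~3, the hypothesis of Lemma~\ref{L:line}(b) holds in normalized variables, with $\beta_1$ the exponent just used. From now on $\beta$ denotes the smaller exponent given by that case of the lemma.

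Working in normalized variables, put $b=b_\nu$ and $m_0(r)=\sup_{B_r}|\nabla W|$. Let $(p,p')\in\Rn\times\R$ be a unit vector spanning $\ell$. Then
\begin{equation}\label{pp}
|p'\,\nabla W-p\,b(x\cdot\nu)|\le Cr^\beta\big(m_0(r)+b(r)\big)\qquad\text{in }B_r.
\end{equation}
Taking suprema, we get
\[
\big|\,|p'|m_0(r)-|p|b(r)\big|\le Cr^\beta\big(m_0(r)+b(r)\big).
\]
On the other hand, \eqref{close} shows that $m_0(r/2)/m_0(r)=(1+O(\sigma))\,b(r/2)/b(r)$ for $r\le c(\sigma)$. Choosing $\sigma$ small and iterating,
\[
c\,r^{\beta/2}\le m_0(r)/b(r)\le Cr^{-\beta/2},\qquad0<r\le1.
\]
Evaluating the last two displays at a universally small $r$, we find that both $|p|$ and $|p'|$ are bounded below by a universal constant. Hence $m_0\asymp b$ on $(0,1]$. By \eqref{pp} and \eqref{close}, $p/p'=a'\nu$ with $a'\asymp1$. Integrating \eqref{pp} along rays, we arrive at
\[
|W-a'\BB_\nu(x\cdot\nu)|\le Cr^{1+\beta}b(r)\qquad\text{in }B_r,\quad 0<r\le1.
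\]

In the original variables the coefficient is $a=a'A\vf(r_0)/b_\nu(r_0)$. By \eqref{sep}, $0<a\le Cr_0^\delta$. For $r\le r_0$ we obtain
\[
\sup_{B_r}|W-a\BB_\nu(x\cdot\nu)|\le Ca\,(r/r_0)^\beta rb_\nu(r)\le Cr^{1+\beta}b_\nu(r).
\]
For $r_0\le r\le1$ the same bound holds, because $M\le A\vf$ and $a\le Cr^\delta$ there. Finally, $|w-W|\le2r^2\le Cr^{1+\beta}b_\nu(r)$ in $Q_r$. This proves \eqref{expansion}, and it shows that $a>0$ exactly at the regular points. The proof of Theorem~\ref{T:2} is complete.\qed

\section{Optimal regularity and examples}\label{S:opt}

\begin{proof}[Proof of Theorem~\ref{T:1}]
It suffices to consider $q>0$, since the constants do not depend on $q$. Let $\bar b=\max_eb_e$. Then $\bar b(2r)\le2\bar b(r)$, and $r\le C\bar b(r)$ for $r\le1$. We use the classical maximum principle for second differences, see \cite{C}. For $|h|\le1/2$ put
\[
V(x,t)=u(x+h,t)+u(x-h,t)-2u(x,t).
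\]

Suppose first that $w(x+h,t)=0$. Then either $w(x-h,t)=0$, or the segment joining the two points meets $\Gamma(u)$. By \eqref{expansion}, in both cases
\[
V(x,t)\le|h|^2+w(x-h,t)\le C|h|\,\bar b(|h|).
\]
The same holds if $w(x-h,t)=0$.

For a general $Z$, let $\theta$ be the first time at which one of the two processes $Z\pm(h,0)+\mathcal X$ enters $\{w=0\}$. The martingale and supermartingale properties of Section~\ref{S:exist} give
\[
V(Z)\le\E\big[e^{-q\theta}V(Z+\mathcal X_\theta)\big]\le C|h|\,\bar b(|h|).
\]
Together with $D_x^2u\ge-I$, this shows that $u$ is differentiable in $x$, and that
\[
|u(x+h,t)-u(x,t)-h\cdot\nabla u(x,t)|\le C|h|\,\bar b(|h|).
\]
We compare these expansions at two points of $Q_r(Z)$, with $|h|\asymp r$, and use $|\p_tu|\le1$. We obtain $\osc_{Q_r(Z)}\nabla u\le C(\bar b(r)+r)\le C\bar b(r)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:3}]
(i) For a symmetric process, \cite[Proposition~2.4]{BGR} states that the renewal function is comparable, with absolute constants, to
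\[
\Big(\int\min\{1,(z\cdot e)^2/r^2\}\,d\mu\Big)^{-1/2}.
\]
By \eqref{H2}, \eqref{H3} and \eqref{tails}, this quantity is comparable to $\sqrt{T(r)}$.

(ii) The descending ladder height process of $X\cdot e$ is a stable subordinator of index $\alpha\,\Pp(X_1\cdot e<0)$, see \cite[Chapter~VIII]{B}. Its renewal function is a multiple of $r^{\gamma(e)}$.

(iii) By Krein's theory of strings, see \cite{KM}, we have $\LL=\Psi(\p_t-\Delta)$, where $\Psi$ is the complete Bernstein function given for $\zeta>0$ by
\[
\Psi(\zeta)=\inf\Big\{\int_0^\infty\big(|f'|^2+\zeta f^2\big)\,\omega\,dy\ :\ f(0)=1\Big\}.
\]
Let $T_0(r)=\int_0^r\omega^{-1}$. The Cauchy--Schwarz inequality and the $A_2$ condition give $r^{-2}\int_0^r\omega\asymp1/T_0(r)$. The choice $f=(1-T_0/T_0(r))_+$ then shows that $\Psi(r^{-2})\le C/T_0(r)$. Conversely, either $f\ge1/2$ on $(0,r)$, or $\int_0^r|f'|^2\omega\ge1/(4T_0(r))$. Hence $\Psi(r^{-2})\asymp1/T_0(r)$.

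The weight $\omega^{-1}$ belongs to $A_p$ for some $p<2$. Therefore
\[
c(R/r)^{\ve}\le T_0(R)/T_0(r)\le C(R/r)^p\qquad(r<R)
\]
for some $\ve>0$. Interpolating by powers along a sparse geometric sequence, we find $T\asymp T_0$ satisfying \eqref{H1}. In particular $\Psi(0^+)=0$, and $\Psi(\zeta)=o(\zeta)$ at infinity. Thus $\Psi(\zeta)=\int(1-e^{-\zeta\tau})\,m(d\tau)$ for a measure $m$ on $(0,\infty)$, and
\[
\J=(4\pi\tau)^{-n/2}e^{-|z|^2/4\tau}\,dz\,m(d\tau),\qquad d_r=0,\qquad\int\min\{1,\tau/r^2\}\,m(d\tau)\asymp\frac1{T(r)}.
\]
This gives \eqref{H2}. By \eqref{H1}, the values of $\tau$ outside $[r^2/S,Sr^2]$ contribute at most $CS^{-\la/2}/T(r)$ to the last integral. Taking $S$ large we obtain \eqref{H3}, after reducing $\la$. It remains to apply (i).
\end{proof}

\begin{rmrk}\label{R:sharp}
Every profile is attained. Let $q=1$, let $X$ be the process generated by $-L$, and let $I$ be the infimum of $X\cdot e$ up to an independent exponential time of mean $1$. By Mordecki's formula \cite{M}, the value of the payoff $(1-e^y)_+$, $y=x\cdot e$, is $\E(1-e^{y-y_0+I})_+$, where $y_0=\log\E e^I<0$. It is optimal to stop on entering $(-\infty,y_0]$. The value is therefore the same for a smooth obstacle $\psi\le(1-e^y)_+$ which equals $1-e^y$ on $(-\infty,y_0/2]$. For small $r>0$, at $y=y_0+r$,
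\[
u-\psi=\E(e^{r+I}-1)_+\ge\tfrac r2\,\Pp(I>-r/2)\ge c\,r\,b_e(r).
\]
The last inequality is Lemma~\ref{L:bar}(ii), applied to the survival probability $y\mapsto\Pp(I>-y)$, which is a supersolution for $y>0$. In particular, the exponent in Corollary~\ref{C:3}(ii) cannot be improved.
\end{rmrk}

\appendix
\section{}

In this appendix we prove the facts about $L\in\F$ that were used above. The use of renewal functions as barriers is borrowed from probability, see \cite{BGR} and the references there. For symmetric operators of order $2s$, related estimates are in \cite{RW2,GR}.

\subsection{Maximum principles and compactness}
Inequalities for $Lv$ are understood in the sense of distributions. The function $v$ is always such that the contribution of the long jumps converges locally uniformly. If $v$ is continuous, $Lv\ge\kappa$ near $x$, and $v$ has a global minimum at $x$, then
\begin{equation}\label{MP}
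\kappa+\int\big(v(x+z)-v(x)\big)\,\mu(dz)\le0.
\end{equation}
For smooth $v$ this is clear. In general one adds a small smooth function to make the minimum strict, mollifies, and applies Fatou's lemma.

The class $\F$ is compact in the following sense. Let $L_k\in\F$, and let $\vf_k$ be increasing functions with $\vf_k(1)=1$ which satisfy \eqref{gauge} with fixed constants. Along a subsequence, $T_k$ and $\vf_k$ converge pointwise, the measures $\mu_k$ converge weakly away from the origin, and the drifts $d_r^k$ converge for almost every $r$. By \eqref{tails}, the very short and the very long jumps are uniformly negligible. So the limit is an operator $L\in\F$. Moreover $L_kv_k\to Lv$ in distributions whenever $v_k\to v$ in $L^1_{\rm loc}$ and $|v_k|\le C\vf_k(1+|x|)$. The same is true for $\widetilde L_k$ when this bound holds for $\nabla v_k$.

\begin{lemma}\label{L:jump}
Let $v\ge0$ be continuous in $\Rn$.
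\begin{enumerate}[\upshape(i)]
\item If $Lv\ge0$ in $B_r(x_0)$, then
\[
v(x_0)\ge cT(r)\inf_{x\in B_r(x_0)}\int_{|z|\ge2r}v(x+z)\,\mu(dz).
\]
\item If $Lv\ge0$ in a connected open set $D$, then $v>0$ in $D$ or $v\equiv0$ in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may take $r=1$ and $x_0=0$. Let $\zeta\in C_0^\infty(B_1)$ with $\zeta\ge0$ and $\zeta(0)=1$, and let $A>v(0)$. The function $v-A\zeta$ has a negative minimum at some $x\in B_1$, and $L(v-A\zeta)\ge-CA$ in $B_1$. By \eqref{MP}, $\int_{|z|\ge2}v(x+z)\,d\mu\le CA$.

(ii) Otherwise there is a ball $B\subset D\cap\{v>0\}$ with a zero $x\in D$ of $v$ on its boundary. By \eqref{MP}, $v(x+z)=0$ for $\mu$-a.e.\ $z$. But \eqref{H3}, with $e$ the inner normal and $r$ small, gives $\mu(B-x)>0$.
\end{proof}

\subsection{The profiles}

\begin{lemma}\label{L:profile}
For every $e$ there is a subadditive profile $b_e$. Moreover, there are $\delta$ and $\vf$ for which \eqref{bphi} and \eqref{gauge} hold.
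\end{lemma}

\begin{proof}
Let $X$ be the L\'evy process generated by $-L$. Consider the time $t=\eta T(r)$, with $\eta$ small and universal. By \eqref{H2}, \eqref{tails} and Chebyshev's inequality, the drift and the compensated jumps of size less than $r$ move $X$ by less than $r$ with probability at least $1/2$. Independently, with probability at least $c$, there is exactly one other jump, and it satisfies $z\cdot e\ge r$. Hence $\Pp(X_t\cdot e>0)\ge c$ for all $t>0$, and the same holds for $-e$.

By Rogozin's criteria \cite[Chapter~VI]{B}, the process $X\cdot e$ oscillates and $0$ is regular for both half-lines. In this situation the renewal function of its descending ladder height process is continuous, nondecreasing and subadditive, and it vanishes at $0$. It is also invariant for the process killed on leaving $(0,\infty)$, see \cite{S} and \cite[Lemma~1]{CD}. We normalize it to be $1$ at $1$, extend it by zero, and call it $b=b_e$. The invariance implies that $b(z\cdot e)$ is $\mu$-integrable at infinity, and that $L[b(x\cdot e)]=0$ in $\{x\cdot e>0\}$.

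We now apply Lemma~\ref{L:jump}(i) in $B_{r/2}(re)$ to three functions of $y=x\cdot e$.

First take $v=b$. With $R_j=(2/\la)^jr$, condition \eqref{H3} gives
\[
\sum_{j\ge0}\frac{b(R_j)}{T(R_j)}\le C\,\frac{b(r)}{T(r)}.
\]
Call the left-hand side $\Sigma(r)$. Then $\Sigma(2r/\la)\le(1-c)\Sigma(r)$, so $b/T$ decays like a negative power.

Next take $v(y)=b(r)+b(y)-b(y+r)$. It is nonnegative by subadditivity, and it equals $b(r)$ for $y\le-r$. By \eqref{H3} for $-e$, we get $v(r)\ge cb(r)$, that is, $b(2r)\le(2-c)b(r)$.

Finally take $v(y)=b(y+Sr)-b(y)\ge0$, where $S=1+2/\la$. It is at least $b(r)$ on $[-2r/\la,0]$. By \eqref{H3} for $-e$ and the radius $2r$, we get $b((S+1)r)\ge(1+c)b(r)$.

Altogether there is a universal $\delta\in(0,\la/2)$ such that, for $r<R$,
\[
c\Big(\frac Rr\Big)^{\delta}\le\frac{b(R)}{b(r)}\le C_0\Big(\frac rR\Big)^{3\delta}\min\Big\{\frac Rr,\frac{T(R)}{T(r)}\Big\}.
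\]
Choose $P>1$ with $P^\delta\ge C_0$. Define $\vf(1)=1$ and
\[
\frac{\vf(P^{j+1})}{\vf(P^j)}=P^{-\delta}\min\Big\{P,\frac{T(P^{j+1})}{T(P^j)}\Big\},\qquad j\in\mathbb Z,
\]
and interpolate by powers. Then \eqref{bphi} and \eqref{gauge} follow by multiplying over $j$.
\end{proof}

\subsection{Interior and boundary estimates}
We shall use without further mention that $\vf(1+r\rho)\le C\vf_r(1+\rho)$ for $r\le1$ and $\rho\ge0$.

\begin{lemma}\label{L:int}
If $v$ is continuous, $|v|\le\vf(1+|x|)$ in $\Rn$ and $|Lv|\le1$ in $B_1$, then $[v]_{C^\delta(B_{1/2})}\le C$.
\end{lemma}

\begin{proof}
Multiplying $v$ by a cut-off function equal to $1$ in $B_2$ changes $Lv$ in $B_1$ by a bounded amount. After a mollification we may thus assume that $v$ is smooth, $|v|\le C$, and $|Lv|\le C$ in $B_{7/8}$. By Dynkin's formula for a bump function, $X$ leaves $B_{1/4}$ before time $t$ with probability at most $Ct$. Dynkin's formula for $v$ then gives
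\[
|\E v(x+X_t)-v(x)|\le Ct,\qquad x\in B_{1/2}.
\]

Next we show that $X_{T(\rho)}$ has a density whose gradient has $L^1$ norm at most $C/\rho$, compare \cite{SSW}. By scaling we may take $\rho=1$. For $|\xi|\ge1$, condition \eqref{H3} with $r=\la/|\xi|$ gives
\[
\int_{|z|\le1}(1-\cos\xi\cdot z)\,d\mu\ge c|\xi|^\la.
\]
The derivatives of the symbol of the short jumps grow at most polynomially. So their contribution to $X_1$ has a density which is bounded in the Schwartz class. Convolution with the law of the long jumps does not increase the $L^1$ norm of its gradient.

It follows that $|v(x)-v(y)|\le C(T(\rho)+|x-y|/\rho)$ for $x,y\in B_{1/2}$. We take $\rho=|x-y|^{1/2}$ and recall that $\delta<\la/2$.
\end{proof}

In the last two lemmas $\Pi=\{x_n>0\}$ and $b=b_{e_n}(x_n)$.

\begin{lemma}\label{L:bar}
Let $v$ be continuous in $\Rn$.
\begin{enumerate}[\upshape(i)]
\item Suppose that $v\le\vf(1+|x|)$ in $\Rn$, $v\le0$ in $B_1\setminus\Pi$, and $Lv\le1$ in $B_1\cap\Pi\cap\{v>0\}$. Then $v\le Cb$ in $B_{1/2}$.
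\item Suppose that $v\ge0$ in $\Rn$, $Lv\ge0$ in $B_1\cap\Pi$, and $v\ge1$ on $D=\{x_n\ge1\}\cap\overline{B_{4/\la}}$. Then $v\ge cb$ in $B_{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat b=\min\{b,b(2)\}$. For $0<x_n<1$,
\[
L\hat b(x)=\int\big(b(x_n+z_n)-b(2)\big)_+\,\mu(dz).
\]
By \eqref{H3}, \eqref{bphi} and \eqref{tails}, this lies between two positive universal constants. Let $\zeta\ge0$ be smooth, with $\zeta=0$ in $B_{1/2}$ and $\zeta=1$ outside $B_1$.

(i) After cutting off $v$ outside $B_2$, we may assume that $v\le C_0$, and that $Lv\le C_0$ in the given set. For large $S$, the function $S\hat b+C_0\zeta-v$ is nonnegative outside that set and is a strict supersolution in it. By \eqref{MP} it is nonnegative everywhere.

(ii) Let $\chi$ be smooth and supported in $D$, with $0\le\chi\le1$ and $\chi=1$ on $\{x_n\ge2\}\cap B_{3/\la}$. By \eqref{H3}, $L\chi\le-c$ in $B_1\cap\Pi$. So, for large $S$, the function $\Phi=\hat b-b(2)\zeta+S\chi$ is a strict subsolution in $B_1\cap\Pi$. Outside this set $\Phi\le S\chi\le Sv$. By \eqref{MP}, $Sv\ge\Phi$ everywhere, and $\Phi=b$ in $B_{1/2}$.
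\end{proof}

\begin{lemma}\label{L:liou}
Let $v$ be continuous in $\Rn$.
\begin{enumerate}[\upshape(i)]
\item If $Lv=0$ in $\Rn$ and $|v|\le C\vf(1+|x|)$, then $v$ is constant.
\item Let $Lv=0$ in $\Pi$ and $v=0$ outside $\Pi$. Suppose either that $\sup_{B_R}|v|\le CR^{\delta/4}b(R)$ for $R\ge1$, or that $v$ is a nondecreasing function of $x_n$. Then $v$ is a multiple of $b$.
\end{enumerate}
In particular, the profile is unique, and it depends continuously on $(L,e)$ with respect to locally uniform convergence.
\end{lemma}

\begin{proof}
(i) Suppose that a solution is bounded by $CR^{-\gamma}\vf(R)$ in $B_R$ for all $R\ge1$, where $\gamma\ge0$. By the rescaled Lemma~\ref{L:int}, each increment $v(\cdot+y)-v$ satisfies the same bound with $\gamma+\delta$ in place of $\gamma$. Since $\vf(R)=o(R)$, all increments of $v$ of sufficiently high order vanish. So $v$ is a polynomial of sublinear growth.

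(ii) If $v$ is nondecreasing, the rescaled Lemma~\ref{L:bar}(ii) gives $v(1)\ge c\,v(R)/b(R)$ for $R>2$. It is thus enough to consider the first hypothesis.

Let $|v|\le\vf(1+|x|)$ for a moment, and let $x,y\in B_{1/4}$ with $x_n\ge y_n$. If $x_n\ge2|x-y|^{1/2}$ we apply Lemma~\ref{L:int} in $B_{x_n}(x)$. Otherwise we apply Lemma~\ref{L:bar}(i) at both points. In either case $|v(x)-v(y)|\le C|x-y|^{\delta/2}$. By \eqref{bphi} we may use this at every scale $R\ge1$, and we obtain
\[
\sup_{B_R}|v(\cdot+y)-v|\le CR^{-\delta/4}b(R),\qquad|y|\le1.
\]

We next observe that a solution $f$ in $\Pi$ which obeys this bound, and is nonpositive outside $\Pi$, is nonpositive everywhere. Indeed, the rescaled Lemma~\ref{L:bar}(i) gives $f\le CR^{-\delta/4}b$ in $B_{R/2}$, and we let $R\to\infty$. Applying this to the tangential increments, we find that $v$ depends only on $x_n$.

By Lemma~\ref{L:bar}(i), the number $c_*=\inf_{(0,1]}v/b$ is finite. The function $\tilde v=v-c_*b$ is nonnegative on $(-\infty,1]$. The observation above applies to $\tilde v-\tilde v(\cdot+1)$, and shows that $\tilde v\ge0$ everywhere. If $\tilde v\not\equiv0$, then Lemmas~\ref{L:jump}(ii) and \ref{L:bar}(ii) give $\tilde v\ge cb$ on $(0,1]$. This contradicts the definition of $c_*$.

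Finally, the profiles are equicontinuous by subadditivity and \eqref{bphi}. Any limit of profiles is a profile of the limit operator, so the continuity follows from the uniqueness.
\end{proof}

\end{document}
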